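\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\kk}{\mathbf k}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
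\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\wt}{wt}

\title[Arithmetic mirror symmetry in higher genus]{Arithmetic mirror symmetry
for genus $g$ curves\\ with $n$ marked points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $g\ge2$ and $n\ge1$ we construct a Landau--Ginzburg model over
$\Z[t_0,\dots,t_{n-1}]$ from $n$ explicit charts. We prove that over
$\Z[[t_0,\dots,t_{n-1}]]$ its category of matrix factorizations is equivalent to
the split-closed derived relative Fukaya category of the genus $g$ surface with
$n$ marked points. The mirror map is the identity, up to the sign of $t_0$. The
equivalence specializes to fields of every characteristic. The corresponding
theorem for $g=1$ is due to Lekili and Polishchuk.
\end{abstract}
\maketitle

\section*{Introduction}

The Fukaya category of a closed surface relative to $n$ marked points is defined
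over a ring of integral power series in $n$ variables, and one can ask for a
mirror over the same ring. For the torus this question was answered by Lekili and
Perutz \cite{LPer} when $n=1$, and by Lekili and Polishchuk \cite[Thm.\ A]{LP} for
all $n$: the mirror is the $n$-Tate curve. In this paper we answer it in every
higher genus.

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$ and let
$D=\{z_0,\dots,z_{n-1}\}$ be a set of $n\ge1$ points on it. On the A side we take
the $\Z/2$-graded relative Fukaya category $\cF(\Sigma,D)$ of non-separating
curves, which is linear over $R=\Z[[t_0,\dots,t_{n-1}]]$. A line field on
$\Sigma\setminus z_0$, specified in Section \ref{flat-sec}, gives a $\Z$-graded
version $\cF^{\gr}(\Sigma,D)$ over $R^{\gr}=\Z[[t_1,\dots,t_{n-1}]][t_0]$, where
$\deg t_0=4-4g$.

For the B side, set $r_0=r=2g-1$ and $r_1=\dots=r_{n-1}=1$. The mirror $(\cX,W)$
is obtained by gluing the $n$ charts
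\[
[\mathbb A^3/\mu_{r_i}],\qquad W=X_iY_iZ_i-t_iZ_i^{r_i}
\]
in a ring, where $\mu_{r_i}$ acts with characters $(1,1,-2)$; see Section
\ref{constr-sec}. We write $\MF$ and $\MF^{\gr}$ for the split-closed categories of
$\Z/2$-graded and $\Z$-graded matrix factorizations.

\medskip\noindent
{\bf Theorem A.} {\it Let $g\ge2$ and $n\ge1$. After possibly replacing $t_0$ by
$-t_0$ on one side, there are equivalences of triangulated categories
\[
D^\pi\cF(\Sigma,D)\simeq\MF(\cX_R,W),\qquad
D^\pi\cF^{\gr}(\Sigma,D)\simeq\MF^{\gr}(\cX_{R^{\gr}},W),
\]
linear over $R$ and $R^{\gr}$ respectively.}
\medskip

We do not determine the sign. The proof rests on a rigidity theorem. At $t_0=0$
both sides reduce to perfect complexes on a family $C$ of curves of arithmetic
genus one over $\Z[t_1,\dots,t_{n-1}]$, with one stacky node. Since $t_0$ has
nonzero degree, it deforms the higher products rather than the curve. We show that
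a homogeneous deformation of this kind has an integer invariant, and that it is
unique when the invariant is $1$ (Theorem \ref{rigid-thm}). So the only polygon
through $z_0$ that we need to find is a single bigon.

The same proof gives the following specializations, with the same sign of $t_0$.

\medskip\noindent
{\bf Theorem B.} {\it (i) Let $\kk$ be a regular Noetherian $R$-algebra of finite
Krull dimension, for example a Novikov field of any characteristic. Then there is
a $\kk$-linear equivalence
\[
D^\pi(\cF(\Sigma,D)\otimes\kk)\simeq\MF_{\nil}(\cX_\kk,W),
\]
where $\MF_{\nil}$ is split-generated by the factorizations on which each $Z_i$ is
nilpotent up to homotopy.

(ii) Let $\kk$ be any commutative $R^{\gr}/(t_0)$-algebra. Then there is a
$\kk$-linear equivalence
$D^\pi(\cF^{\gr}(\Sigma,D)\otimes\kk)\simeq\Perf(C_\kk)$.}
\medskip

\emph{Relation to previous work.} Mirror symmetry for closed surfaces of genus
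$g\ge2$ was proved over $\mathbb C$ by Seidel \cite{Se2} and Efimov \cite{Ef}, and
for a large class of mirrors in characteristic zero by Pascaleff and Sibilla
\cite{PS}. Bocklandt and van de Kreeke \cite{BK} use one parameter for each marked
point. They work over $\mathbb C$, and their mirrors are noncommutative Jacobi
algebras of dimers. Relative wrapped categories of surfaces with nonempty boundary
are studied in \cite{EL,Ma}. As far as we know, Theorem A is the first mirror
theorem over the integers for closed surfaces of higher genus, and the first with a
commutative mirror for the full $n$-parameter family for all such $(g,n)$.

The fiber of $C$ at the origin is the stacky ring of projective lines that
\cite{LP2} identifies as a mirror of $\Sigma\setminus D$. Thus Theorem B(ii) is
known when $\kk$ is a field and all $t_i$ vanish. Our theta functions are
truncations of those in \cite{LP}, and the charts with $r_i=1$ are Kn\"orrer
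equivalent, in the sense of \cite{Is,Sh}, to the charts $XY=t_i$ of the $n$-Tate
curve. Gluing matrix factorizations chart by chart follows \cite{Lee,PS}. Computing
a homogeneous coordinate ring from triangles goes back to \cite{Za,LPer}.
Generation by Dehn twist relations and the deformation strategy are due to Seidel
\cite{Se4,Se2}; a versality argument over $\Z$ for Calabi--Yau manifolds appears in
\cite{GHHPS}. Lemma \ref{local-lem} is an integral form of a familiar computation
for gentle algebras, cf.\ \cite{BK2}.

\emph{Outline of Sections.} Section 1 constructs $C$ and proves the rigidity
theorem. Section 2 constructs $(\cX,W)$ and checks the hypothesis of that theorem
on the B side. Section 3 does the same on the A side and deduces Theorems A and B.

\noindent
{\it Conventions.} We put $Q=\Z[t_1,\dots,t_{n-1}]$ and $P=Q[t_0]$, with
$\deg t_i=2-2r_i$. Besides the cohomological degree we use a second grading, called
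\emph{weight}, with values in the $\mathbb Q$-vector space $M$ with basis
$e_1,\dots,e_{n-1}$. We set $e_0=-e_1-\dots-e_{n-1}$ and $\wt(t_i)=e_i$. Distinct
monomials of $P$ differ in degree or in weight. The thick subcategory
split-generated by a set of objects is denoted by $\langle\ \rangle$.

\section{A stacky curve of arithmetic genus $1$ and $A_\infty$-structures}

\subsection{The curve and its theta functions}\label{curve-sec}

Put $s_0=-1/r$, $s_i=i$ for $0<i<n$, $s_n=n+1/r$, and $J=[s_0,s_n]$. Write
$x_+=\max(x,0)$. For $k\ge1$ and $s\in J\cap\frac1k\Z$ define
\[
\theta_{k,s}=\ell^ku^{ks}\prod_{i=1}^{n-1}t_i^{k(s-i)_+}\in Q[\ell,u^{\pm1}].
\]
If $k=k'+k''$ and $ks=k's'+k''s''$, then
\begin{equation}\label{theta-eq}
\theta_{k',s'}\theta_{k'',s''}=\theta_{k,s}
\prod_{i=1}^{n-1}t_i^{k'(s'-i)_++k''(s''-i)_+-k(s-i)_+},
\end{equation}
and the exponents are nonnegative by convexity. So $1$ and the $\theta_{k,s}$ form
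a basis of a $Q$-algebra $\tilde S$, graded by $k$. The endpoints of $J$ occur
exactly when $r\mid k$. Let $S\subset\tilde S$ be the subalgebra spanned by $1$, by
the $\theta_{k,s}$ with $s_0<s<s_n$, and by the sums
$\theta_{k,s_0}+\theta_{k,s_n}$. We define
\[
C=[(\Spec S\setminus V(S_+))/\mathbb G_m],
\]
and we define $\tilde C$ from $\tilde S$ in the same way. These are proper tame
stacks, flat over $Q$. The line bundles $\cO(a)$, $a\in\Z$, are compact generators
of their quasicoherent derived categories.

The toric family $\tilde C$ has one affine chart for each vertex $s_i$. The two end
charts are copies of $[\mathbb A^1_Q/\mu_r]$, with coordinates $X_0$ and $Y_0$, and
$C$ is obtained by identifying their origins. Thus $C$ has charts
\[
C_0=[\Spec(Q[X_0,Y_0]/(X_0Y_0))/\mu_r],\qquad
C_i=\Spec Q[X_i,Y_i]/(X_iY_i-t_i)\quad(0<i<n),
\]
where $\mu_r$ acts with characters $(1,1)$. For $1\le j\le n$ put
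$u_j=u\prod_{0<i<j}t_i$ and $\ell_j=\ell\prod_{0<i<j}t_i^{-i}$, so that
$\theta_{k,s}=\ell_j^ku_j^{ks}$ for $s\in[s_{j-1},s_j]$. The torus
$T_j=\Spec Q[u_j^{\pm1}]$ is identified with $\{X_{j-1}\ne0\}\subset C_{j-1}$ and
with $\{Y_j\neq0\}\subset C_j$ by
\begin{equation}\label{glue-eq}
u_j=X_{j-1}^{r_{j-1}}=Y_j^{-r_j},\qquad
\ell_j=X_{j-1}^{-r_{j-1}s_{j-1}}\lambda_{j-1}=Y_j^{r_js_j}\lambda_j .
\end{equation}
Here $\lambda_i$ is a generator of $\cO(1)$ on $C_i$, of $\mu_{r_i}$-character
$-1$, and subscripts on $C,X,Y,r,\lambda$ are read modulo $n$.

For $i\ne0$ the chart $C_i$ is open in $C$, and for $1<i<n$ it meets
$C_1\cup\dots\cup C_{i-1}$ in $T_i$. The map $C_0\to C$ is an \'etale neighborhood
of the stacky node, whose complement in $C_0$ is $T_1\sqcup T_n$. By Zariski and
Nisnevich gluing \cite{Ry}, a quasicoherent sheaf $\mathcal G$ on $C$ is a family
of sheaves on the $C_i$ identified over the $T_j$, and
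\begin{equation}\label{cech-eq}
R\Gamma(C,\mathcal G)\simeq\Big[\prod_i\Gamma(C_i,\mathcal G)\to
\prod_j\Gamma(T_j,\mathcal G)\Big].
\end{equation}

The toric cohomology $H^*(\tilde C,\cO(k))$ has a monomial basis, which lies in
degree $0$ for $k\ge0$ and in degree $1$ for $k<0$. Consider the map from
$H^0(\tilde C,\cO(k))$ to the sections over the node that takes the difference of
the two values. It is onto for $k>0$ and zero for $k=0$. Hence all
$H^*(C,\cO(k))$ are finite free $Q$-modules, and $H^*(C,\cO(k))=S_k$ for $k>0$.

Finally we introduce weights. Define $\phi:J\to M$ by
\[
\phi(s)=(s-s_0)\nu+\sum_{i=1}^{n-1}(s-i)_+e_i,
\]
where $\nu\in M$ is chosen so that $\phi(s_n)=\phi(s_0)=0$. Setting $\wt(u)=\nu$
and $\wt(\ell)=\nu/r$ gives $\wt(\theta_{k,s})=k\phi(s)$, so $S$ is homogeneous. By
\eqref{glue-eq}, the $X_i,Y_i,\lambda_i$ acquire weights, with
$\wt(X_iY_i)=e_i/r_i$ and $\wt(\lambda_0)=0$.

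\subsection{Hochschild cohomology}

Let $\cP$ be the dg category with objects $\cO(a)$, $a\in\Z$, and with morphism
complexes given by \eqref{cech-eq}. For $U=C_i$ or $T_j$ let $\cP_U$ be the linear
category of the same line bundles on $U$. Hochschild cohomology is taken over $Q$,
and $HH^*(\cdot)_w$ denotes the direct summand computed by cochains of weight $w$.

The category $\cP_{C_0}$ is equivalent to the path algebra $\Lambda$ of the quiver
with vertices $c\in\Z/r$ and arrows $x_c,y_c:c\to c+1$, with relations $xy=yx=0$.

\begin{lem}\label{local-lem}
There are classes $\eta\in HH^1(\Lambda)_0$ and $\beta\in HH^{2r}(\Lambda)_{-e_0}$
such that the elements $\beta^j$ and $\eta\beta^j$, $j\ge1$, form a $Q$-basis of
$HH^{\ge2}(\Lambda)$. Moreover, $[\eta\beta^{j-1},\beta]=\pm\beta^j$.
\end{lem}

\begin{proof}
We use the bimodule resolution of a quadratic monomial algebra \cite{Ba}. A
$d$-cochain $\varphi$ sends each alternating path of length $d$ to an element of
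$\Lambda$ with the same endpoints. The cup product is concatenation, and
\[
(\partial\varphi)(a_1\cdots a_{d+1})=a_1\varphi(a_2\cdots a_{d+1})
+(-1)^{d+1}\varphi(a_1\cdots a_d)a_{d+1}.
\]
Let $\omega$ be an alternating word and $p$ a power of $x$ or $y$, with lengths
congruent modulo $r$. Denote by $(\omega|p)$ the free module of rank $r$ of
cochains taking paths of type $\omega$ to paths of type $p$. For $m\ge0$ we have
direct summands
\[
(y\cdots y\,|\,x^m)\to(x\cdots y\,|\,x^{m+1})\oplus(y\cdots x\,|\,x^{m+1})
\to(x\cdots x\,|\,x^{m+2})
\]
of the cochain complex, and similar ones with $x,y$ exchanged. All four component
maps are isomorphisms, so these summands are acyclic. In degrees at least $2$ there
remain only the summands
\[
(x\cdots y\,|\,1)\oplus(y\cdots x\,|\,1)\to(x\cdots x\,|\,x)\oplus(y\cdots y\,|\,y)
\]
in degrees $d,d+1$, with $d$ even and divisible by $r$. Since $r$ is odd, $d=2rj$.
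For the same reason, all alternating paths run along one cycle of length $2r$,
which uses each arrow once. The summand is the cellular cochain complex of this
cycle, so its cohomology is free of rank one in each of the two degrees.

Let $\beta$ send every alternating path of length $2r$ to the idempotent at its
endpoints. Let $\eta$ be the derivation that fixes $x_0$ and kills the other
arrows. Then $\beta^j$ is the constant function $1$ on the cycle and $\eta\beta^j$
is dual to one edge, so these classes are generators. The bracket with $\eta$
measures the degree in $x_0$, which gives $[\eta,\beta]=\pm\beta$. Also
$[\beta,\beta]\in HH^{4r-1}(\Lambda)=0$. The last formula follows by the Leibniz
rule.
\end{proof}

\begin{prop}\label{HH-prop}
Restriction to $C_0$ defines a map $\rho:HH^*(\cP)\to HH^*(\Lambda)$ that preserves
brackets. It is an isomorphism in degree $d$ and weight $-me_0$ whenever $d\ge3$
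and $m\ge0$.
\end{prop}

\begin{proof}
Let $f:U\to C$ be one of the $C_i$ or $T_j$. We first check that
\begin{equation}\label{etale-eq}
HH^*(\cP_U,\cP_U)\to HH^*(\cP,\cP_U)
\end{equation}
is an isomorphism. The derived category of $\cP$-bimodules is the quasicoherent
derived category of $C\times_QC$, and likewise for $U$ (see \cite{BFN}). By
adjunction and flat base change, the target of \eqref{etale-eq} is
\[
\Ext^*_{C\times C}(\Delta_*\cO_C,\Delta_*f_*\cO_U)
=\Ext^*_{U\times U}(h_*\cO,\Delta_*\cO_U),
\]
where $h:U\times_CU\to U\times U$ is the natural finite map. The morphism $f$ is
\'etale and separated, and it preserves stabilizers. Hence $U\times_CU$ is the
disjoint union of the diagonal and a substack whose image misses the support of
$\Delta_*\cO_U$. The second part contributes nothing, which proves the claim.

Define $\rho$ by composing $HH^*(\cP)\to HH^*(\cP,\cP_{C_0})$ with the inverse of
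\eqref{etale-eq}. It preserves brackets by the argument of \cite{Ke}. Namely, the
Hochschild complex of the upper triangular category of the functor
$\cP\to\cP_{C_0}$ has dg Lie projections to both Hochschild complexes, and the
projection to that of $\cP$ is a quasi-isomorphism by \eqref{etale-eq}.

Now \eqref{cech-eq} gives a Mayer--Vietoris sequence. Since $HH^{\ge2}(T_j)=0$, we
get $HH^d(\cP)\simeq\bigoplus_iHH^d(C_i)$ for $d\ge3$. For $i\neq0$ the Hochschild
cohomology of the hypersurface $C_i$ is computed by
\[
\cO(C_i)[\partial_X,\partial_Y,\zeta],\qquad
\partial_X\mapsto Y_i\zeta,\quad\partial_Y\mapsto X_i\zeta,
\]
where $\partial_X,\partial_Y$ are odd of degree $1$, and $\zeta$ has degree $2$ and
weight $-e_i$ (see \cite{GGRV}). The sequence $X_i,Y_i$ is regular in $\cO(C_i)$.
So the cohomology in degrees at least $2$ is $\bigoplus_{j\ge1}(Q/t_i)\zeta^j$.
Every weight occurring here has negative $e_i$-coordinate, whereas that of $-me_0$
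is $m$.
\end{proof}

\subsection{Rigidity}

\begin{defi}
A \emph{deformation} is a minimal $P$-linear $A_\infty$-category $\cE$ with objects
$a\in\Z$ and morphism spaces $H^*(C,\cO(b-a))[t_0]$, whose products preserve
weight, together with a weight-preserving quasi-isomorphism $\cE/t_0\to\cP$ sending
$a$ to $\cO(a)$.
\end{defi}

Write the products of $\cE$ as $\mu=\sum_mt_0^m\mu_{(m)}$. Then $\mu_{(m)}$ is a
Hochschild cochain of degree $2+m(2r-2)$ and weight $-me_0$. The
\emph{Kodaira--Spencer class} is $\kappa=[\mu_{(1)}]\in HH^{2r}(\cP)_{-e_0}$. By
Lemma \ref{local-lem} we have $\rho(\kappa)=c\beta$ with $c\in Q$ of weight zero,
that is, with $c\in\Z$. We call $c$ the \emph{index} of $\cE$. We will use that
Kodaira--Spencer classes are natural. For a functor $\cE\to\cE'$ between families
over the $t_0$-line, the two classes have the same image in
$HH^*(\cE/t_0,\cE'/t_0)$, as one sees by differentiating the functor equations.

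\begin{thm}\label{rigid-thm}
Any two deformations of index $\pm1$ are $A_\infty$-isomorphic over $P$, after
possibly replacing $t_0$ by $-t_0$ in one of them.
\end{thm}

\begin{proof}
Let $\mu,\mu'$ be the two structures. By uniqueness of minimal models we may assume
$\mu_{(0)}=\mu'_{(0)}$. After a change of sign both indices are $1$, and then
$\kappa=\kappa'$ by Proposition \ref{HH-prop}.

Suppose that $\mu\equiv\mu'\bmod t_0^m$, where $m\geq1$. Then
$\alpha=\mu'_{(m)}-\mu_{(m)}$ is a cocycle of degree $d=2+m(2r-2)$ and weight
$-me_0$. If $\alpha=\partial\chi$, the gauge transformation $\id\pm t_0^m\chi$
makes the structures agree modulo $t_0^{m+1}$. This covers the case $m=1$. By Lemma
\ref{local-lem} and Proposition \ref{HH-prop} it also covers every $m$ with
$2r\nmid d$.

In the remaining case $m>1$ and $d=2rj$. Then $j\ge2$ and $m\equiv1\bmod r$, so
$m\ge4$. Write $\rho[\alpha]=q\beta^j$ with $q\in Q$. The class $q\eta\beta^{j-1}$
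has degree $1+(m-1)(2r-2)\ge3$ and weight $-(m-1)e_0$. By Proposition \ref{HH-prop}
it equals $\rho[\psi]$ for a homogeneous cocycle $\psi$, and by Lemma
\ref{local-lem} the bracket $[\psi,\mu_{(1)}]$ is cohomologous to $\pm\alpha$. The
gauge transformation $\id\pm t_0^{m-1}\psi$ changes $\mu$ by
$\pm t_0^{m-1}[\psi,\mu]$ modulo $t_0^{2m-2}$. Since $[\psi,\mu_{(0)}]=0$ and
$2m-2>m$, the change is $\pm t_0^m[\psi,\mu_{(1)}]$ modulo $t_0^{m+1}$. With the
right sign, this reduces us to the case where $\alpha$ is exact.

The groups $H^*(C,\cO(k))$ lie in degrees $0$ and $1$. So a cochain of degree $d'$
vanishes on fewer than $d'-1$ inputs. Hence our gauge transformations have no
constant terms, and only finitely many of them affect any given number of inputs.
Their infinite composition is therefore defined over $P$.
\end{proof}

\section{The mirror Landau--Ginzburg model}

\subsection{Construction}\label{constr-sec}

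For $i\in\Z/n$ put
\[
U_i=[\Spec P[X_i,Y_i,Z_i]/\mu_{r_i}],\qquad
F_i=X_iY_i-t_iZ_i^{r_i-1},\qquad W=Z_iF_i,
\]
where $\mu_{r_i}$ acts with characters $(1,1,-2)$. Set $\deg X_i=\deg Y_i=0$ and
$\deg Z_i=2$, so that $\deg F_i=0$ and $\deg W=2$. The open substack
$\{X_i\ne0\}$ is the affine scheme with coordinates $X_i^{\pm r_i}$, $Y_i/X_i$ and
$X_i^2Z_i$. Since
\[
F_i/X_i^2=Y_i/X_i-t_i(X_i^2Z_i)^{r_i-1}X_i^{-2r_i},
\]
we may use $F_i/X_i^2$ as the second coordinate instead. We identify both
$\{X_{j-1}\ne0\}\subset U_{j-1}$ and $\{Y_j\ne0\}\subset U_j$ with
$U_j'=\Spec P[u_j^{\pm1},f,z]$, by \eqref{glue-eq} and
\[
f=F_{j-1}/X_{j-1}^2=F_j/Y_j^2,\qquad z=X_{j-1}^2Z_{j-1}=Y_j^2Z_j .
\]
On $U_j'$ both potentials equal $fz$. We denote the resulting ring of charts by
$(\cX,W)$. As with the Tate curve, one may view it as the quotient of an infinite
chain of charts by $\Z$, but we use only the gluing diagram. The formulas
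\eqref{glue-eq} also define a line bundle $\cO(1)$ on $\cX$.

By a \emph{coefficient ring} we mean a regular Noetherian $P$-algebra $\kk$ of
finite Krull dimension. We treat two cases together. Either $\kk$ is ungraded and
complexes are $\Z/2$-graded, or $\kk$ is an evenly graded $P$-algebra and complexes
are $\Z$-graded. In this section we omit the superscript $\gr$.

A factorization on a chart is a finite free graded equivariant module with an
operator $\delta$ of degree $1$ such that $\delta^2=W$. A factorization on
$\cX_\kk$ is a family of factorizations $E_i$ on the $U_{i,\kk}$, with homotopy
equivalences between their restrictions to the $U'_{j,\kk}$. The morphism complex
is the homotopy fiber of $\prod_i\hom_{U_i}\to\prod_j\hom_{U_j'}$. In other words,
we take the homotopy limit of the dg categories of the charts. The category
$\MF(\cX_\kk,W)$ is the idempotent completion of its homotopy category. We get
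$\MF_{\nil}$ by requiring a power of $Z_i$ to be null-homotopic on $E_i$ for
each $i$.

\subsection{Generating objects on the B side}

On $U_i$ consider the Koszul factorization
\[
K=\cO\oplus\cO\xi_i,\qquad\delta(1)=Z_i\xi_i,\qquad\delta(\xi_i)=F_i,
\]
where $\xi_i$ has degree $-1$ and character $2$. These glue by
$\xi_{j-1}/X_{j-1}^2=\xi_j/Y_j^2$. Put $K(a)=K\otimes\cO(a)$, and let $\cK_U$ be
the dg category of the $K(a)$ on a chart $U$.

The projection $K\to(\cO/Z_i)\xi_i$ has contractible kernel, and $F_i$ is not a
zero divisor modulo $Z_i$. Hence $H^*(K^\vee\otimes K)=\cO/(Z_i,F_i)$, and so
\begin{equation}\label{K-eq}
H^*\cK_{U_i}=\cP_{C_i}\otimes_Q\kk,\qquad H^*\cK_{U_j'}=\cP_{T_j}\otimes_Q\kk,
\end{equation}
compatibly with restriction.

\begin{lem}\label{cone-lem}
For any factorization $E$ on $U_{i,\kk}$ and any $m\ge1$, the cone of
multiplication by $Z_i^m$ on $E$ lies in $\langle K(a):a\in\Z\rangle$.
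\end{lem}

\begin{proof}
By the octahedral axiom we may take $m=1$. The quotient $\bar E=E/Z_iE$ is a finite
free equivariant complex over $A=\kk[X_i,Y_i]$. Up to shift and twist, both
$\Cone(Z_i)$ and $\bar E\otimes_AK$ surject onto $\bar E$ with contractible kernel.
So they represent the same functor on free factorizations, and they are homotopy
equivalent.

The ring $A$ has finite global dimension. Thus $\bar E$ is homotopically
projective, and its modules of cycles and boundaries have finite projective
resolutions. Hence $\bar E$ is split-generated by the twists of $A$ in the homotopy
category. Now tensor with $K$.
\end{proof}

\begin{prop}\label{B-gen-prop}
The objects $K(a)$ split-generate $\MF_{\nil}(\cX_\kk,W)$. For $\kk=R$ or $R^{\gr}$
one has $\MF_{\nil}=\MF$.
\end{prop}

\begin{proof}
If $Z_i^m$ is null-homotopic on $E_i$, then $E_i$ is a summand of $\Cone(Z_i^m)$.
By Lemma \ref{cone-lem} it is split-generated by the $K(a)$ on $U_i$. So
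$\MF_{\nil}$ embeds fully faithfully in the homotopy limit $\mathcal D$ of the
unbounded derived categories of the $\cK_{U_i}$ and $\cK_{U_j'}$. Its objects are
compact in $\mathcal D$, because the diagram is finite and they are compact on each
chart.

Let $N\in\mathcal D$. The restriction functors are localizations. So, by
\eqref{K-eq}, the cohomology modules of $N$ on the charts glue to a quasicoherent
sheaf $\mathcal H$ on $C$. The Mayer--Vietoris sequence shows that
$\Hom^*(K(a),N)$ surjects onto $\Gamma(C,\mathcal H(-a))$. If these groups vanish
for all $a$, then $\mathcal H=0$ and $N=0$. Thus the $K(a)$ are compact generators
of $\mathcal D$, and so they split-generate all compact objects \cite{Ne}.

For $\kk=R$ or $R^{\gr}$ we can differentiate the matrix identity $\delta^2=W$ with
respect to $t_i$. This gives $[\delta,\partial_{t_i}\delta]=-Z_i^{r_i}$, which
proves the second assertion.
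\end{proof}

\subsection{The associated deformation}

\begin{prop}\label{B-def-prop}
The graded dg category of the objects $K(a)$ on $\cX_P$ has a minimal model $\cB$
that is a deformation of index $\pm1$. It remains a model after any base change
from $P$.
\end{prop}

\begin{proof}
Setting $\wt(\xi_i)=-\wt(Z_i)=e_i/r_i$ puts a weight grading on $\cK_{U_i}$. The
two gradings induced on $\cK_{U_j'}$ need not agree on $f$ and $z$, but they agree
on $u_j$ and $\ell_j$. We therefore replace $\cK_{U_j'}$ in the diagram by
\[
\cK_{U_j'}\longleftarrow\cP_{T_j}[t_0]\longrightarrow\cK_{U_j'},
\]
with one of the two gradings at each end. The arrows send a section to
multiplication by that section, and they are quasi-isomorphisms by \eqref{K-eq}. So
the homotopy limit changes only by a quasi-isomorphism, and it is now graded by
weight.

By \eqref{K-eq} and \eqref{cech-eq} its morphism complexes have cohomology
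$H^*(C,\cO(b-a))[t_0]$. These complexes and their cohomology are free over $P$,
which has finite global dimension. So they are homotopy equivalent to their
cohomology, and homological perturbation gives a minimal model $\cB$ compatible
with base change. Modulo $t_0$ each category in the diagram has cohomology only in
degree $0$. Truncation identifies the diagram with its $H^0$, whence
$\cB/t_0\simeq\cP$. Thus $\cB$ is a deformation. Let $c$ be its index.

By naturality, $c\beta$ is the Kodaira--Spencer class of $\cK_{U_0}$. In that
category only the differential depends on $t_0$, so the class is represented by the
$1$-cochain $[\partial_{t_0}\delta,-]$. Correcting by the coboundary of the
$0$-cochain $\partial_{t_0}\delta$, we see that it is also represented by the
central element $\pm[\delta,\partial_{t_0}\delta]=\mp Z_0^r$.

Suppose that a prime $p$ divides $c$, and take $\kk=\Fp$ with all $t_i=0$. Then
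$Z_0^r$ vanishes in $HH^*(\cK_{U_0})$, so it acts by zero on every object of the
derived category of $\cK_{U_0}$. Consider the factorization $E$ given by
$W=X_0\cdot Y_0Z_0$, and the module $N=\hom(K(\cdot),E)$. The cone of $Z_0^r$ on
$N$ is perfect by Lemma \ref{cone-lem}, and $N$ is a summand of this cone. But up
to shift and twist, $N$ corresponds under \eqref{K-eq} to the module
$\Fp[X_0,Y_0]/(X_0)$ over $\Fp[X_0,Y_0]/(X_0Y_0)$, which is not perfect. This
contradiction shows that $c=\pm1$.
\end{proof}

\section{Relative Fukaya categories of genus $g$ curves and homological mirror
symmetry}

Put $\Sigma_0=\Sigma\setminus D$ and choose a Liouville form on it. We use the
construction of the relative Fukaya category in \cite{LPer} and
\cite[Sec.\ 3]{LP}. The objects of $\cF(\Sigma,D)$ are exact non-separating simple
closed curves in $\Sigma_0$, with an orientation and a spin structure. A disc $v$
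in $\Sigma$ is counted with coefficient $\pm\prod_it_i^{v\cdot z_i}$. The objects
of $\cF^{\gr}(\Sigma,D)$ carry in addition a grading. We need the following
standard properties.

\begin{itemize}
\item[(F1)] The categories do not depend on the Liouville form, up to
quasi-equivalence. Every non-separating curve is isotopic in $\Sigma_0$ to an exact
one, which is unique up to Hamiltonian isotopy. The complex $CF^*(L,L)$ can be
taken to be the cohomology of the circle.

\item[(F2)] For pairwise transverse curves the differential and the product count
immersed bigons and triangles, including constant triangles at triple points. Mark
each nontrivial spin structure by a point $\star$ on the curve. A triangle with
even corners has sign $(-1)^{\#\star}$ \cite[Sec.\ 7]{Se2}.

\item[(F3)] If $c$ has the nontrivial spin structure, there is an exact triangle
\[
CF^*(c,L)\otimes c\xrightarrow{\ \mathrm{ev}\ }L\longrightarrow\tau_c(L).
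\]
\end{itemize}

Property (F3) is Seidel's triangle \cite[Sec.\ 17]{SeB}, in the relative form used
in \cite[Sec.\ 3]{LP}. Higher genus causes no difficulty in its construction. The
twist is supported away from $D$, so sections of the Lefschetz fibration can be
weighted by their intersections with $D$. The nodal fiber is aspherical, so there
are no bubbles, and the sections in Seidel's vanishing theorem miss $D$. The
resulting map from $\Cone(\mathrm{ev})$ to $\tau_c(L)$ is a quasi-isomorphism
modulo $(t_0,\dots,t_{n-1})$, hence a quasi-isomorphism by Nakayama's lemma.

\subsection{A flat model of the surface}\label{flat-sec}

Take the cylinder $J\times\R/\Z$ with coordinates $(s,y)$, and cut each boundary
circle into $r$ intervals at the points $y\in\frac1r\Z$. Glue the interval with
midpoint $y$ on the right to the interval with midpoint $-y$ on the left, by a
translation. This identifies $(s_n,y)$ with $(s_n,y+2/r)$ for $y\in\frac1r\Z$. As
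$r$ is odd, all endpoints become one point $z_0$, of cone angle $2\pi r$. So the
resulting surface has genus $(r+1)/2=g$. We take it as $\Sigma$, with area form
$ds\wedge dy$ and with $z_i=(i,0)$ for $0<i<n$. The horizontal line field defines
$\cF^{\gr}$, and the cone angle gives $\deg t_0=2-2r$.

We call the image of the boundary circles the \emph{seam}. The \emph{gates} are the
$r$ midpoints on the seam and the points $(i,\frac12)$ for $0<i<n$. Let $V_j$ be
the core of the annulus $s_{j-1}<s<s_j$. For $a\in\Z$ let
\[
H_a=\{y=\tfrac12-as\}.
\]
The ends of this segment are midpoints at heights $\frac12\pm\frac ar$, so $H_a$ is
a simple closed geodesic. It passes from one annulus to the next through gates. We
orient it by $s$ and grade it by its angle in $(-\pi/2,\pi/2)$. We give it the
nontrivial spin structure, with $\star$ at a fixed irrational value of $s$. As on
the torus, $CF^*(H_a,H_b)$ lies in degree $0$ for $a<b$ and in degree $1$ for
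$a>b$.

The curves $H_0,\dots,H_{r-1}$ cross the seam at distinct gates, and
\begin{equation}\label{twist-eq}
H_{a+r}\simeq\prod_j\tau_{V_j}^{m_j}(H_a),\qquad m_j=r(s_j-s_{j-1})\in\Z_{>0}.
\end{equation}
Hence $H_0,\dots,H_r$ form a basis of $H_1(\Sigma;\R)$, and we can choose a
Liouville form $\vartheta$ for which they are exact. Then all $H_a$ are exact,
because $\int_{H_{a+r}}\vartheta-\int_{H_a}\vartheta$ does not depend on $a$. To
see this, note that in each annulus the two curves form a loop and
$\vartheta-s\,dy$ is closed. Neither the homology class of the loop nor the
integral of $s\,dy$ over it depends on $a$.

\subsection{Generating objects for the relative Fukaya category}

\begin{lem}\label{A-gen-lem}
For every $a$, the objects $H_a,\dots,H_{a+r}$ split-generate both
$D^\pi\cF^{\gr}(\Sigma,D)$ and $D^\pi\cF(\Sigma,D)$.
\end{lem}

\begin{proof}
Write $\mathcal T=\langle H_a,\dots,H_{a+r}\rangle$ in either category. Call a
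gradable curve \emph{good} if, with the nontrivial spin structure, it lies in the
graded version of $\mathcal T$. It then lies in the other version too. Let $G$ be
the subgroup of the pure mapping class group of $(\Sigma,D)$ generated by twists in
good curves. By (F3), for $\psi\in G$ we have $L\in\mathcal T$ if and only if
$\psi(L)\in\mathcal T$.

\noindent{\bf Step 1.} \emph{The curves $V_j$ are good.}
By \eqref{twist-eq} and (F3), there is a map $H_a\to H_{a+r}$ whose cone is an
iterated extension of $m_j$ equally graded copies of each $V_j$. Distinct $V_j$
have no Floer cohomology with each other. So for $V=V_j$ the category $\mathcal T$
contains a twisted complex $(N\otimes V,\ A\gamma)$. Here $N\neq0$ is free, $A$ is
a strictly triangular matrix, and $\gamma$ generates $HF^1(V,V)$. The endomorphism
algebra of $V$ is formal for degree reasons, so $A$ is a closed endomorphism of
this complex. Its cone is $N[\sigma]\otimes V$ with differential
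$A(\gamma+\partial_\sigma)$, where $\sigma$ is an odd variable of degree $-1$.
Conjugation by $1\pm\gamma\sigma$ turns the differential into $A\partial_\sigma$.
Since $A$ kills a basis vector, $V[1]$ is a summand of the cone.

\noindent{\bf Step 2.} \emph{There is an $A_{2g}$-chain of good curves.}
Fix a point $o\in V_1$ with $y=\frac12$. For each of the $r$ midpoint heights
$y\in(0,1)$, join $(s_0,y)$ to $o$ and $o$ to $(s_n,1-y)$ by straight segments in
$J\times(0,1)$, and smooth the corner. We get closed curves $h_1,\dots,h_r$. Each
is obtained from one of $H_a,\dots,H_{a+r-1}$ by twists in the $V_j$, so it is
good. The $2g$ curves $V_1,h_1,\dots,h_r$ cross each other at $o$ and nowhere else.
Their regular neighborhood $\Sigma_1$ is the double cover of a disc branched at
$2g+1$ points, and the curves lie over the edges of a star joining these points.
The half twists in these edges generate the braid group, so $\Sigma_1$ contains an
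$A_{2g}$-chain $c_1,\dots,c_{2g}$ of good curves. The complement of $\Sigma_1$ is a
disc containing $D$, and the chain relation \cite[Sec.\ 4.4]{FM} reads
\begin{equation}\label{chain-eq}
(\tau_{c_1}\cdots\tau_{c_{2g}})^{4g+2}=\tau_{\partial\Sigma_1}.
\end{equation}

\noindent{\bf Step 3.} \emph{The group $G$ contains every pure mapping class that
becomes trivial on $(\Sigma,z_0)$.}
By the Birman exact sequence \cite[Sec.\ 4.2]{FM}, it suffices to show that $G$
contains the point-pushing subgroup $\pi=\pi_1(\Sigma_0\cup z_i,z_i)$ for each
$0<i<n$. The subgroup $\Pi=\pi\cap G$ is invariant under $G$. It contains the
circle $\{s=i\}$, whose push is $(\tau_{V_i}\tau_{V_{i+1}}^{-1})^{\pm1}$. Suppose
that a loop $\alpha\in\Pi$ crosses a good curve $c$ exactly once. Then $\Pi$
contains $\tau_c(\alpha)\alpha^{-1}$ and $\alpha^{-1}\tau_c(\alpha)$, which are $c$
joined to $z_i$ along the two halves of $\alpha$. Taking $\alpha=\{s=i\}$, we get
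based copies of $h_1,\dots,h_r$ in $\Pi$. Taking $\alpha=h_1$, we get all the
$V_j$, joined to $z_i$ inside the cylinder. The latter loops generate the
fundamental group of the punctured cylinder. The former cross the seam once each,
one through each interval. So $\Pi=\pi$ by van Kampen's theorem.

\noindent{\bf Step 4.} Let $L$ be any object. It is non-separating, so it misses
some disc containing $D$. An isotopy fixing $z_0$ moves this disc to
$\Sigma\setminus\Sigma_1$ and returns the other marked points to their places. By
Step 3 we may therefore assume that $L\subset\Sigma_1$. Then the left side of
\eqref{chain-eq} takes $L$ to an even shift of itself. Composing the maps in (F3)
gives a morphism $L\to L[2m]$ with cone in $\mathcal T$. By (F1) it is a scalar $b$
times the identity.

The map $L'\to\tau_c(L')$ in (F3) induces zero on $HF^*(c,-)$. Hence $b$
annihilates $HF^*(c_j,L)$ for every $j$. The $c_j$ span $H_1(\Sigma)$, so one of
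them has nonzero intersection number with $L$. For that curve $HF^*(c_j,L)$ has
positive rank. As the ground ring is a domain, $b=0$. So $L[1]$ is a summand of the
cone, and $L\in\mathcal T$.
\end{proof}

\subsection{Calculations in the relative Fukaya category}

We first put weights on the morphisms between the $H_a$. The union of the open
annuli and the gates has the same fundamental group as $\Sigma_0$. For paths in
this union the integral $\int\phi'(s)\,dy\in M$ is a homotopy invariant. On a
positive loop around $z_i$ it equals the jump of $\phi'$, which is $e_i$; this
holds for $i=0$ as well. Along $H_a$ it has the single-valued primitive
$-a\phi(s)$. Give a generator of $CF^*(H_a,H_b)$ with coordinate $s$ the weight
$(b-a)\phi(s)$. Integrating over the boundary of a disc $v$, we get
\begin{equation}\label{weight-eq}
\sum_{i=0}^{n-1}(v\cdot z_i)e_i=\sum\wt(\text{inputs})-\wt(\text{output}).
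\end{equation}
So all products preserve weight. Degree and weight determine a monomial, so every
structure constant is an integer multiple of a monomial. Hence the full
subcategories on the $H_a$ in $\cF^{\gr}(\Sigma,D)$ and $\cF(\Sigma,D)$ are obtained
by base change from one minimal $A_\infty$-category $\cA$ over $P$.

\begin{lem}\label{triangle-lem}
There are weight-preserving isomorphisms
$\hom_{\cA/t_0}(H_a,H_b)\simeq S_{b-a}$ for $a<b$, under which composition is
multiplication in $S$.
\end{lem}

\begin{proof}
Put $k=b-a$. The points of $H_a\cap H_b$ correspond to $s\in J\cap\frac1k\Z$, with
$s_0$ and $s_n$ identified. Send an interior point to $\theta_{k,s}$ and a point on
the seam to $\theta_{k,s_0}+\theta_{k,s_n}$.

A nonconstant immersed triangle that misses $z_0$ develops onto a Euclidean
triangle. If its interior met the seam, it would contain a vertical segment of
positive length in the seam with both ends at gates. Every such segment passes
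through $z_0$. So the triangle lifts to the strip $J\times\R$. In the strip, for
inputs with coordinates $s',s''$ and with slope differences $k',k''$, there is
exactly one triangle up to translation. Its output is at
$s=(k's'+k''s'')/(k'+k'')$. Its boundary crosses the vertical line through the
points $\star$ an even number of times, so its sign is $+$. By \eqref{weight-eq}
its multiplicities at the $z_i$ are the exponents in \eqref{theta-eq}. Finally, the
constant triangle at a point of the seam accounts for the two terms with
$s'=s''=s_0$ and $s'=s''=s_n$ together.
\end{proof}

\begin{prop}\label{A-def-prop}
There is a weight-preserving quasi-isomorphism $\cA/t_0\simeq\cP$ sending $H_a$ to
$\cO(a)$. Thus $\cA$ is a deformation.
\end{prop}

\begin{proof}
Let $\cS$ be the directed subcategory of $\cA/t_0$, formed by the morphisms from
$H_a$ to $H_b$ with $a<b$ and by adjoined strict units. It lies in degree $0$, so
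it has no higher products. By Lemma \ref{triangle-lem}, $\cS$-modules are graded
$S$-modules, and viewing elements of $S$ as sections gives a dg functor
$\cS\to\cP$. Consider the weight-preserving $A_\infty$-functor
\[
\Phi(L)=CF^*(-,L)|_{\cS}\otimes^{\mathbb L}_{\cS}\cP .
\]
Its target is the derived category of $C$, and the tensor product is the
sheafification of graded modules. The unit of $H_b$ gives a module map
$\cS(-,H_b)\to CF^*(-,H_b)$, which is a quasi-isomorphism at every $H_a$ with
$a<b$. So its cone has $S_+$-torsion cohomology. Hence $\Phi(H_b)\simeq\cO(b)$, and
for $a<b$ the functor $\Phi$ induces the isomorphism
$S_{b-a}\simeq H^*(C,\cO(b-a))$.

To treat $a\ge b$, extend scalars to $\Z[[t_1,\dots,t_{n-1}]]$. The same formula
then defines $\Phi$ on all of $\cF^{\gr}(\Sigma,D)/t_0$. For fixed $a$, the objects
$L$ for which $\Hom^*(H_a,L)\to\Hom^*(\cO(a),\Phi(L))$ is bijective form a thick
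subcategory. It contains $H_{a+1},\dots,H_{a+r+1}$, so by Lemma \ref{A-gen-lem} it
contains every $H_b$. Finally, a homogeneous map of finitely generated $Q$-modules
that is bijective after completion is bijective.
\end{proof}

\begin{prop}\label{A-index-prop}
The deformation $\cA$ has index $\pm1$.
\end{prop}

\begin{proof}
We first find a bigon through $z_0$. Since $g\ge2$, there is a separating simple
closed curve in $\Sigma$ that meets both $H_0$ and $V_1$ essentially. Move it to
pass through $z_0$, and let $c_+,c_-$ be the boundary curves of an annulus around
it. Put $L=H_0$ and $L'=(\tau_{c_+}\tau_{c_-}^{-1})^m(V_1)$ in
$\Sigma\setminus z_0$. Twists in separating curves preserve winding numbers, so
$L'$ is gradable. For geometric intersection numbers in $\Sigma\setminus z_0$,
Ivanov's inequality \cite[Lem.\ 4.2]{Iv} gives
\[
i(L,L')\ge(m-2)\sum_\pm i(L,c_\pm)\,i(c_\pm,V_1)-i(L,V_1).
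\]
Choose $m$ so that $i(L,L')\ge2$, and put the curves in minimal position in
$\Sigma\setminus z_0$. Then every immersed bigon meets $z_0$.

In $\Sigma$ the curve $L'$ is isotopic to $V_1$, which meets $L$ once. By the bigon
criterion \cite[Sec.\ 1.2]{FM} there is an embedded bigon in $\Sigma$, and it must
contain $z_0$. It is the only bigon with the given input and output. Indeed, the
boundaries of two such bigons differ by multiples of $[L]$ and $[L']$, and these
classes are independent in $H_1(\Sigma)$. After an isotopy fixing $z_0$, the other
marked points miss the curves and this bigon. By (F1) we may use a Liouville form
for which both curves are exact. Then the differential of $CF^*(L,L')$ vanishes
modulo $t_0$ and has a matrix entry $\pm t_0$.

Suppose that a prime $p$ divides the index, and reduce $\cF^{\gr}(\Sigma,D)$ modulo
$(p,t_1,\dots,t_{n-1})$. By Proposition \ref{HH-prop}, the Kodaira--Spencer class
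of the resulting family over $\Fp[t_0]$ restricts to zero on the $H_a$. These
objects split-generate, and Hochschild cohomology is Morita invariant. So
$\mu_{(1)}=\partial\chi$ on the whole category, for a cochain $\chi$ of degree
$2r-1$. The constant term of $\chi$ vanishes, since self-Floer complexes lie in
degrees $0$ and $1$. Hence on $CF^*(L,L')$ the linear part of $\mu_{(1)}$ is a
commutator with the differential at $t_0=0$, and so it is zero. This contradicts
the entry $\pm t_0$.
\end{proof}

\subsection{Proofs of Theorems A and B}

\begin{proof}[Proof of Theorem A]
By Propositions \ref{B-def-prop}, \ref{A-def-prop} and \ref{A-index-prop}, both
$\cA$ and $\cB$ are deformations of index $\pm1$. Theorem \ref{rigid-thm} gives an
isomorphism $\cA\simeq\cB$ over $P$, after possibly changing the sign of $t_0$.
Extend scalars to $R^{\gr}$, or to $R$ with the grading reduced modulo $2$. By Lemma
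\ref{A-gen-lem}, the split-closed triangulated envelope of $\cA$ becomes the
derived relative Fukaya category. By Proposition \ref{B-gen-prop}, that of $\cB$
becomes the category of all matrix factorizations. The resulting equivalences send
$H_a$ to $K(a)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The $H_a$ still split-generate after any extension of scalars. For (i), tensor the
isomorphism $\cA\simeq\cB$ with $\kk$ and apply Proposition \ref{B-gen-prop}. For
(ii), tensor the quasi-isomorphism of Proposition \ref{A-def-prop} with $\kk$, and
use that the $\cO(a)$ split-generate $\Perf(C_\kk)$.
\end{proof}

\end{document}
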